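\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\GL}{GL}
\newcommand\Aff{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Unirational sextic double solids]
{Smooth unirational sextic double solids and their rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{14E08 (primary), 14J45, 14G05 (secondary)}

\begin{abstract}
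Let $X$ be a double cover of $\PP^3$ branched over a smooth sextic surface. Iskovskikh proved that $X$ is never rational, and it has been an open problem whether $X$ can be unirational. We show that it can, by giving an explicit family of examples with four moduli. It follows that each of the $105$ families of smooth complex Fano threefolds has a unirational member. The construction works over the ground field, and so yields a smooth sextic double solid over $\QQ$ with a Zariski dense set of rational points. Finally we obtain smooth unirational sextic double covers of $\PP^n$ for every $n \geq 3$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The last family of Fano threefolds}
Let $X$ be a smooth \emph{sextic double solid}, that is, a double cover of $\PP^3$ branched over a smooth surface of degree $6$. Then $X$ is a Fano threefold with $(-K_X)^3=2$, the smallest possible value. Over $\CC$ it is birationally superrigid by a theorem of Iskovskikh \cite{Isk80}, and in particular it is not rational. It is an old problem to decide whether $X$ can be unirational.

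Smooth complex Fano threefolds are known to be unirational, with the possible exception of quartic threefolds, double Veronese cones and their blow-ups, and sextic double solids (see \cite[Ch.~10, Ch.~12]{IP99}). Segre \cite{Seg60} found a smooth unirational quartic threefold in 1960. Massarenti \cite[Thm.~B]{Mas26} has recently found smooth unirational double Veronese cones, using the work of Cheltsov--Loginov--Orlov--Prokhorov \cite{CLOP26} on del Pezzo surfaces of degree $1$. He also constructed unirational sextic double solids with terminal factorial singularities. However, as recorded in the introductions of \cite{Mas26} and \cite{CT26}, no \emph{smooth} unirational sextic double solid was known. We show that such threefolds exist.

\begin{theorem} \label{thm:main}
Let $k$ be a field with $\chr k \neq 2,3,5$. For a linear form $L \in k[x_0,x_1,x_2,x_3]$, consider the sextic double solid
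$$X_L: \quad w^2 = x_0^6 + x_0^5x_1 + x_1^5x_2 + x_2^5x_3 + x_3^5L \quad \subset \PP(1,1,1,1,3).$$
\begin{enumerate}
\item For every $L$, there is a dominant rational map $\PP^3 \dashrightarrow X_L$ defined over $k$.
\item If $L = \lambda x_3$ with $\lambda \in k \setminus \{0, 5^{105}/6^{126}\}$, then $X_L$ is smooth.
\item If $k = \CC$, then each smooth $X_L$ is isomorphic to $X_{L'}$ for only finitely many $L'$. Thus the smooth $X_L$ depend on $4$ moduli.
\end{enumerate}
\end{theorem}

In particular, smooth unirational sextic double solids exist over every field of characteristic $0$ or at least $7$. This was the one remaining case of the following statement.

\begin{corollary} \label{cor:Fano}
Each of the $105$ deformation families of smooth complex Fano threefolds contains a unirational member.
\end{corollary}

Note that sextic double solids depend on $68$ moduli. Our method says nothing about the general one, whose unirationality remains open.

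The proof of Theorem \ref{thm:main} runs as follows. Consider the rational curves in $\PP(1,1,1,1,3)$ along which the $x_i$ are linear and $w$ is cubic in a parameter. Such a curve meets $X_L$ in $6$ points, and if $5$ of these coincide then the last one depends rationally on the curve. The curves having contact of order $5$ with $X_L$ at some point of the surface $x_3=0$ form a threefold, and we prove that this threefold is unirational. The term $x_3^5L$ plays no part in the contact conditions; it only serves to make $X_L$ smooth. The three monomials $x_0^5x_1$, $x_1^5x_2$, $x_2^5x_3$ can be multiplied by arbitrary independent constants by rescaling $x_1,x_2,x_3$, \emph{without extracting any roots}. The five contact conditions are linear in these three constants, and on eliminating them one is left with two quadratic equations in the four coefficients of $w$. Our threefold is therefore fibred over a line in quartic del Pezzo surfaces. This fibration has a section, hence its total space is unirational.

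The use of the residual intersection of osculating curves along a special surface goes back to Segre's work on quartics \cite{Seg60}. For del Pezzo surfaces of degree $1$, curves with contact of order $5$ were used to produce rational points by Ulas \cite{Ula08} and by Salgado--van Luijk \cite{SvL14}. Taking the monomials of an equation as new coordinates is a familiar device from the theory of Delsarte surfaces \cite{Shi86}. The calculations below are short and can be checked by hand.

\subsection{Rational points}
Rational points on a Fano variety over a number field are expected to become Zariski dense after a finite extension. For smooth sextic double solids this is open in general. Cheltsov--Tschinkel \cite{CT26} have recently given examples where it holds, by dominating them with elliptically fibred threefolds. Taking $L=x_3$ in Theorem \ref{thm:main}, we obtain an example where no extension is needed.

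\begin{corollary} \label{cor:Q}
The sextic double solid
$$w^2 = x_0^6 + x_0^5x_1 + x_1^5x_2 + x_2^5x_3 + x_3^6$$
is smooth and unirational over $\QQ$. In particular, its $\QQ$-points are Zariski dense.
\end{corollary}

\subsection{Higher dimensions}
A general double cover of $\PP^n$ with branch locus of given degree is unirational once $n$ is sufficiently large \cite{CMM02}. As Theorem \ref{thm:main} may be applied over a function field, it gives examples of degree $6$ in all dimensions where the cover is Fano.

\begin{theorem} \label{thm:higher}
Let $k$ be a field with $\chr k \neq 2,3,5$ and let $n \geq 3$. For every sextic form $H \in k[x_0,\dots,x_n]$ in the ideal $(x_3,\dots,x_n)^5$, the double cover
$$w^2 = x_0^6 + x_0^5x_1 + x_1^5x_2 + x_2^5x_3 + H$$
of $\PP^n$ is unirational over $k$. Moreover, $H$ may be chosen so that this cover is smooth.
\end{theorem}

\section{Generalities} \label{sec:generalities}

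Throughout the paper $k$ is a field with $\chr k \neq 2,3,5$. An integral variety over a field $K$ is \emph{unirational} over $K$ if its function field embeds over $K$ into a purely transcendental extension of $K$. This extension may then be taken to have transcendence degree equal to the dimension of the variety.

\subsection{Intersections of two quadrics}
We require two classical facts.

\begin{lemma} \label{lem:quadrics}
Let $K$ be a field with $\chr K \neq 2$, let $n \geq 3$, and let $q,r$ be quadratic forms over $K$ in $n+1$ variables. Assume that the binary form $\det(\lambda q + \mu r)$ is non-zero and has $n+1$ distinct roots in $\PP^1(\bar{K})$. Let $S \subset \PP^n$ be given by $q=r=0$.
\begin{enumerate}
\item The scheme $S$ is smooth and geometrically integral of dimension $n-2$.
\item If $n=4$ and $S(K) \neq \emptyset$, then $S$ is unirational over $K$.
\end{enumerate}
\end{lemma}
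\begin{proof}
For the smoothness and the dimension see \cite[Prop.~2.1]{Rei72}; integrality follows as a complete intersection of positive dimension is geometrically connected. When $n=4$, the surface $S$ is a quartic del Pezzo surface, and such a surface is unirational as soon as it has a rational point. See \cite[Thm.~29.4, Thm.~30.1]{Man86}, and \cite[Prop.~5.19]{Pie12} for arbitrary fields.
\end{proof}

\subsection{Osculating curves}
Let $f \in k[x_0,x_1,x_2,x_3]$ be a sextic form which is not a square over $\bar{k}$. Then
$$X: \quad w^2 = f(x_0,x_1,x_2,x_3) \quad \subset \PP(1,1,1,1,3)$$
is a geometrically integral threefold. It is smooth if and only if the partial derivatives of $f$ have no common zero in $\PP^3(\bar{k})$.

In the chart $x_3=1$, a curve of the kind described in the introduction is given by three linear polynomials and one cubic polynomial in a parameter $u$, for which $f-w^2$ has degree at most $1$ in $u$. The next lemma is a criterion for the residual points of a family of such curves to sweep out $X$. It involves only leading coefficients, which will allow us to treat all $L$ at once.

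\begin{lemma} \label{lem:dominant}
Let $M$ be a finitely generated extension of $k$ of transcendence degree $3$. Let
$$\xi_i = p_iu + b_i \in M[u], \qquad 0 \leq i \leq 3,$$
with $p_0 \neq 0$, and let $\eta \in M[u]$ have degree exactly $3$. Assume the following.
\begin{enumerate}
\item We have $f(\xi_0,\xi_1,\xi_2,1) - \eta^2 = \xi_3$.
\item The differentials $d(p_1/p_0)$, $d(p_2/p_0)$, $d(p_3/p_0)$ form a basis of $\Omega_{M/k}$.
\end{enumerate}
Then $k(X)$ embeds into $M$ over $k$.
\end{lemma}
\begin{proof}
Put $\omega = d(p_1/p_0) \wedge d(p_2/p_0) \wedge d(p_3/p_0)$. The $M[u]$-module $\Omega_{M[u]/k}$ is free of rank $4$, and $du \wedge \omega$ generates its top exterior power. We may therefore define $J, J' \in M[u]$ by
\begin{align*}
d\xi_0 \wedge d\xi_1 \wedge d\xi_2 \wedge d\xi_3 &= J \, du \wedge \omega, \\
d\xi_0 \wedge d\xi_1 \wedge d\xi_2 \wedge d\eta &= J' \, du \wedge \omega.
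\end{align*}
We have $d\xi_i = (u\,dp_i + db_i) + p_i\,du$. As $\wedge^4 \Omega_{M/k} = 0$, each non-zero term in the expansion of the first product takes $p_i\,du$ from exactly one factor. Hence $\deg J \leq 3$, and the coefficient of $u^3$ in $J$ does not depend on the $b_i$. This coefficient is $p_0^4$, since
$$d(p_0u) \wedge d(p_1u) \wedge d(p_2u) \wedge d(p_3u) = (p_0u)^3\, d(p_0u) \wedge \omega = p_0^4u^3 \, du \wedge \omega.$$
Thus $\deg J = 3$. On the other hand, differentiating $(1)$ gives $J = -2\eta J'$. As $\deg \eta = 3$, we deduce that $J' \in M^*$. Consequently $d\xi_0, d\xi_1, d\xi_2, d\eta$ generate $\Omega_{M[u]/k}$.

By $(2)$ we have $p_3 \neq 0$, so we may set $u_0 = -b_3/p_3$. By $(1)$, the point
$$P = [\xi_0(u_0) : \xi_1(u_0) : \xi_2(u_0) : 1 : \eta(u_0)]$$
lies in $X(M)$. Let $M' \subset M$ be the field generated over $k$ by these coordinates. Evaluation at $u_0$ is a surjection of $k$-algebras $M[u] \to M$, hence it induces a surjection $\Omega_{M[u]/k} \to \Omega_{M/k}$. The differentials of the coordinates of $P$ therefore span $\Omega_{M/k}$. This means that $\Omega_{M/M'} = 0$, so that $M/M'$ is finite and separable. In particular $M'$ has transcendence degree $3$. The image of $P$ is thus the generic point of $X$, and $M' \cong k(X)$.
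\end{proof}

\section{A family of quartic del Pezzo surfaces} \label{sec:family}
In this section we construct the field $M$ to which Lemma \ref{lem:dominant} will be applied.

\subsection{Definitions and basic properties}
Let $a,m_1,m_2,m_3,w_0,w_1,w_2,w_3$ be coordinates on $\Aff^8_k$, and consider the polynomials
\begin{align*}
G(u) &= u^6 + m_1u^5(u+1) + m_2(u+1)^5(u+a) + m_3(u+a)^5, \\
W(u) &= w_3u^3 + w_2u^2 + w_1u + w_0.
\end{align*}

\begin{definition}
We let $V \subset \Aff^8_k$ be the closed subscheme on which $G - W^2$ has degree at most $1$ in $u$.
\end{definition}

Comparing the coefficients of $u^6,\dots,u^2$, we see that $V$ is given by
\begin{align}
w_3^2 &= 1 + m_1 + m_2, \label{eqn:6} \\
2w_2w_3 &= m_1 + (a+5)m_2 + m_3, \label{eqn:5} \\
2w_1w_3 + w_2^2 &= 5(a+2)m_2 + 5am_3, \label{eqn:4} \\
2w_0w_3 + 2w_1w_2 &= 10(a+1)m_2 + 10a^2m_3, \label{eqn:3} \\
2w_0w_2 + w_1^2 &= 5(2a+1)m_2 + 10a^3m_3. \label{eqn:2}
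\end{align}
On $V$ we have
\begin{equation} \label{eqn:linear}
G(u) - W(u)^2 = Au + B,
\end{equation}
where
\begin{equation} \label{eqn:A}
A = (5a+1)m_2 + 5a^4m_3 - 2w_0w_1, \qquad B = am_2 + a^5m_3 - w_0^2.
\end{equation}

We study $V$ by means of the projection $a: V \to \Aff^1$. Write $V_K$ for its generic fibre, where $K = k(a)$, and $V_0$ for its fibre over $a=0$. Let $h$ be a homogenising variable and put
\begin{align*}
P_5 &= 2w_2w_3 - w_3^2 + h^2, & P_4 &= 2w_1w_3 + w_2^2, \\
P_3 &= 2w_0w_3 + 2w_1w_2, & P_2 &= 2w_0w_2 + w_1^2.
\end{align*}
We define two quadratic forms in $h,w_0,\dots,w_3$, with coefficients in $k[a]$, by
\begin{align*}
q &= (4a^3 - 2a)P_4 + (1 + 2a - 4a^2 - 2a^3)P_3 + 2(a^2 + a - 1)P_2, \\
r &= 5a(a^2 + a - 1)P_5 + (1 + a - 4a^2 - a^3)P_4 + \tfrac{1}{2}(a^2 + 3a - 2)P_3.
\end{align*}
At $a=0$ these specialise to the forms
$$q_0 = P_3 - 2P_2, \qquad r_0 = P_4 - P_3,$$
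which do not involve $h$.

\begin{lemma} \label{lem:fibres}
The coordinates $w_0,\dots,w_3$ identify $V_K$ with the chart $h=1$ of
$$S: \quad q = r = 0 \quad \subset \PP^4_K,$$
and identify $V_0$ with the subscheme $q_0 = r_0 = 0$ of $\Aff^4_k$.
\end{lemma}
\begin{proof}
We use \eqref{eqn:6} to eliminate $m_1$. With $h=1$, the other four equations become
\begin{equation} \label{eqn:span}
(P_5,P_4,P_3,P_2) = m_2\,v + m_3\,v',
\end{equation}
where
$$v = (a+4,\ 5a+10,\ 10a+10,\ 10a+5), \qquad v' = (1,\ 5a,\ 10a^2,\ 10a^3).$$
Regard $q$ and $r$ as linear forms in $(P_5,P_4,P_3,P_2)$. Expanding shows that both vanish on $v$ and on $v'$. At $a=0$ the vectors $v,v'$ are linearly independent, as are the linear forms $q,r$; the same is therefore true over $K$. In both cases, then, \eqref{eqn:span} is equivalent to $q=r=0$ together with two equations expressing $m_2$ and $m_3$ as linear combinations of the $P_i$.
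\end{proof}

\begin{proposition} \label{prop:DP4}
The scheme $S$ is a smooth quartic del Pezzo surface which is unirational over $K$. The fibre $V_0$ has dimension $2$.
\end{proposition}
\begin{proof}
As a form in $w_0,\dots,w_3$, the combination $\alpha P_2 + \beta P_3 + \gamma P_4$ has determinant
$$\left|\begin{matrix}
0 & 0 & \alpha & \beta \\
0 & \alpha & \beta & \gamma \\
\alpha & \beta & \gamma & 0 \\
\beta & \gamma & 0 & 0
\end{matrix}\right| = \beta^4 - 3\alpha\beta^2\gamma + \alpha^2\gamma^2.$$
Taking $(\alpha,\beta,\gamma) = (-2\lambda, \lambda - \mu, \mu)$, we find that $\lambda q_0 + \mu r_0$ has determinant
\begin{align*}
D_0(\lambda,\mu) &= \lambda^4 + 2\lambda^3\mu - 2\lambda^2\mu^2 + 2\lambda\mu^3 + \mu^4 \\
&= \bigl(\lambda^2 + (1+\sqrt{5})\lambda\mu + \mu^2\bigr)\bigl(\lambda^2 + (1-\sqrt{5})\lambda\mu + \mu^2\bigr).
\end{align*}
The two factors have discriminants $2 \pm 2\sqrt{5}$, whose product is $-16 \neq 0$. They have no common root, since their difference is $2\sqrt{5}\lambda\mu$ and neither vanishes at $[1:0]$ or $[0:1]$. Hence $D_0$ has $4$ distinct roots and $\mu D_0$ has $5$ distinct roots. By Lemmas \ref{lem:quadrics} and \ref{lem:fibres}, the fibre $V_0$ is the affine cone over a curve in $\PP^3$, so has dimension $2$.

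The variable $h$ occurs in $q$ and $r$ only through the term $5a(a^2+a-1)h^2$ of $r$. Thus
$$\det(\lambda q + \mu r) = 5a(a^2+a-1)\,\mu\, D(\lambda,\mu),$$
where $D$ is a binary quartic form over $k[a]$ which specialises to $D_0$ at $a=0$. The discriminant of $\mu D$ is a polynomial in $a$ which does not vanish at $a=0$, hence is non-zero in $K$. Finally, all the $P_i$ vanish at
$$[h:w_0:w_1:w_2:w_3] = [1:0:0:0:1],$$
so that $S(K) \neq \emptyset$. The result now follows from Lemma \ref{lem:quadrics}.
\end{proof}

\begin{remark}
The monomial $x_0^6$ in Theorem \ref{thm:main} accounts for the term $u^6$ of $G$, and so for the term $h^2$ of $P_5$. Without it, $V_K$ would be a cone over a curve of genus $1$, which is not unirational.
\end{remark}

\subsection{A special point}
We shall verify Condition $(2)$ of Lemma \ref{lem:dominant} at a single point. The identity
$$u^6 - \tfrac{4}{5}u^5(u+1) + \tfrac{4}{5}(u+1)^5u + \tfrac{4}{5}u^5 - (u^3 + 2u^2 + 2u)^2 = \tfrac{4}{5}u$$
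shows that $V$ contains the $k$-point $o$ given by
$$a = 0, \qquad (m_1,m_2,m_3) = \left(-\tfrac{4}{5},\tfrac{4}{5},\tfrac{4}{5}\right), \qquad (w_0,w_1,w_2,w_3) = (0,2,2,1),$$
and that $A(o) = 4/5$.

\begin{lemma} \label{lem:point}
The scheme $V$ is smooth of dimension $3$ at $o$, and the differentials of $m_1$, $m_2$ and $A/m_3^5$ form a basis of its cotangent space there.
\end{lemma}
\begin{proof}
As $V$ is defined by $5$ equations in $\Aff^8$, it suffices to show that a tangent vector $(\dot{a},\dot{m}_i,\dot{w}_j)$ to $V$ at $o$ which is killed by these three differentials is zero. So suppose that $\dot{m}_1 = \dot{m}_2 = 0$. Then \eqref{eqn:6} gives $\dot{w}_3 = 0$, and \eqref{eqn:5}--\eqref{eqn:2} give
\begin{align*}
2\dot{w}_2 &= \tfrac{4}{5}\dot{a} + \dot{m}_3, \\
2\dot{w}_1 + 4\dot{w}_2 &= 8\dot{a}, \\
2\dot{w}_0 + 4\dot{w}_1 + 4\dot{w}_2 &= 8\dot{a}, \\
4\dot{w}_0 + 4\dot{w}_1 &= 8\dot{a}.
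\end{align*}
Adding half of the fourth equation to the second and subtracting the third, we obtain $4\dot{a} = 0$. Hence
$$\dot{a} = 0, \qquad \dot{w}_1 = -2\dot{w}_2, \qquad \dot{w}_0 = 2\dot{w}_2, \qquad \dot{m}_3 = 2\dot{w}_2.$$
From \eqref{eqn:A} we then get $\dot{A} = -4\dot{w}_0 = -8\dot{w}_2$. The logarithmic derivative of $A/m_3^5$ along our vector is therefore
$$\frac{\dot{A}}{A} - 5\frac{\dot{m}_3}{m_3} = -10\dot{w}_2 - \frac{25}{2}\dot{w}_2 = -\frac{45}{2}\dot{w}_2.$$
As $\chr k \neq 2,3,5$, this vanishes only if $\dot{w}_2 = 0$, in which case the whole vector is zero.
\end{proof}

\begin{corollary} \label{cor:M}
Let $M$ be the function field of the irreducible component of $V$ which contains $o$.
\begin{enumerate}
\item The field $M$ has transcendence degree $3$ over $k$, and embeds over $k$ into a rational function field $k(a,s,t)$.
\item The functions $m_1,m_2,m_3,w_3$ are non-zero in $M$.
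\item The differentials $dm_1$, $dm_2$, $d(A/m_3^5)$ form a basis of $\Omega_{M/k}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma \ref{lem:point} there is a unique such component, and it has dimension $3$. It meets $V_0$, but is not contained in $V_0$ as $\dim V_0 = 2$. It therefore dominates $\Aff^1$. As $V_K$ is an open subscheme of the integral surface $S$, we find that $M = K(S)$, and $(1)$ follows from Proposition \ref{prop:DP4}. Part $(2)$ holds because these functions do not vanish at $o$, and $(3)$ follows from Lemma \ref{lem:point}.
\end{proof}

\section{Sextic double covers} \label{sec:proofs}
We now prove the results stated in the introduction. Write
$$f_L = x_0^6 + x_0^5x_1 + x_1^5x_2 + x_2^5x_3 + x_3^5L.$$
The restriction of $f_L$ to the line $x_2=x_3=0$ is $x_0^5(x_0+x_1)$. Hence $f_L$ is not a square over $\bar{k}$, and Lemma \ref{lem:dominant} applies to $X_L$.

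\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection*{Unirationality}
Let $M$ be as in Corollary \ref{cor:M}, and define $c_1,c_2,c_3 \in M^*$ by
$$c_1 = m_1, \qquad c_2 = m_2/c_1^5, \qquad c_3 = m_3/c_2^5.$$
The substitution
$$(x_0,x_1,x_2,x_3) = \bigl(u,\ c_1(u+1),\ c_2(u+a),\ c_3\bigr)$$
turns $x_0^6 + x_0^5x_1 + x_1^5x_2 + x_2^5x_3$ into $G(u)$. To pass to the chart $x_3=1$, we put
$$\xi_0 = \frac{u}{c_3}, \qquad \xi_1 = \frac{c_1(u+1)}{c_3}, \qquad \xi_2 = \frac{c_2(u+a)}{c_3}, \qquad \eta = \frac{W(u)}{c_3^3}.$$
Here $\eta$ has degree $3$, as $w_3 \neq 0$. By \eqref{eqn:linear}, the polynomial
$$\xi_3 := f_L(\xi_0,\xi_1,\xi_2,1) - \eta^2 = \frac{Au + B}{c_3^6} + L(\xi_0,\xi_1,\xi_2,1)$$
has degree at most $1$ in $u$. Let $p_i$ be the coefficient of $u$ in $\xi_i$. Then $p_0 = 1/c_3 \neq 0$ and
$$\frac{p_1}{p_0} = m_1, \qquad \frac{p_2}{p_0} = \frac{m_2}{m_1^5}, \qquad \frac{p_3}{p_0} = c_2^{25}\,\frac{A}{m_3^5} + L(1,c_1,c_2,0).$$
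Since $c_1,c_2 \in k(m_1,m_2)$, the differentials of these three ratios are obtained from $dm_1$, $dm_2$, $d(A/m_3^5)$ by a triangular matrix with diagonal entries $1$, $m_1^{-5}$, $c_2^{25}$. By Corollary \ref{cor:M} they form a basis of $\Omega_{M/k}$. Lemma \ref{lem:dominant} and Corollary \ref{cor:M} now give embeddings
$$k(X_L) \hookrightarrow M \hookrightarrow k(a,s,t)$$
over $k$. This proves $(1)$.

\subsubsection*{Smoothness}
Let $L = \lambda x_3$ with $\lambda \neq 0$. The partial derivatives of $f_L$ are
$$x_0^4(6x_0 + 5x_1), \qquad x_0^5 + 5x_1^4x_2, \qquad x_1^5 + 5x_2^4x_3, \qquad x_2^5 + 6\lambda x_3^5.$$
Suppose that they have a common zero in $\PP^3(\bar{k})$. If $x_0=0$ then $x_1x_2 = 0$, and in either case the last two derivatives force $x_1=x_2=x_3=0$, which is absurd. So we may take $x_0=1$. The first three derivatives then show that $x_1,x_2,x_3$ are non-zero, with
$$x_1 = -\frac{6}{5}, \qquad \frac{x_2}{x_1} = -\frac{1}{5x_1^5} = \frac{5^4}{6^5}, \qquad \frac{x_2}{x_3} = -5\left(\frac{x_2}{x_1}\right)^5 = -\frac{5^{21}}{6^{25}}.$$
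The last one gives $\lambda = -(x_2/x_3)^5/6 = 5^{105}/6^{126}$. This proves $(2)$.

\subsubsection*{Moduli}
Let $k = \CC$. The double cover $X \to \PP^2{}^{+1}$ defining a smooth sextic double solid is its anticanonical map. Hence two such threefolds are isomorphic if and only if their sextic forms lie in the same $\GL_4(\CC)$-orbit. The forms $f_L$ make up an affine space $\mathcal{A}$ of dimension $4$, and by $(2)$ a dense open subset of $\mathcal{A}$ gives smooth threefolds. We must show that each orbit meets $\mathcal{A}$ in a finite set.

It is enough to prove that the tangent spaces at $f_L$ to $\mathcal{A}$ and to the orbit of $f_L$ meet only in $0$. The former consists of the sextics divisible by $x_3^5$, and the latter of the sums $\sum_i \ell_i \,\partial f_L/\partial x_i$ with $\ell_i$ linear. Suppose that such a sum is divisible by $x_3^5$. Denoting reduction modulo $x_3$ by a bar, we obtain
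\begin{equation} \label{eqn:syzygy}
x_0^4\bigl((6x_0 + 5x_1)\bar{\ell}_0 + x_0\bar{\ell}_1\bigr) + x_1^4\bigl(5x_2\bar{\ell}_1 + x_1\bar{\ell}_2\bigr) + x_2^5\bar{\ell}_3 = 0.
\end{equation}
No monomial of degree $6$ is divisible by two of $x_0^4,x_1^4,x_2^4$, so the three summands vanish separately. Thus $\bar{\ell}_1$ is divisible by both $6x_0+5x_1$ and $x_1$, hence is zero, and then every $\bar{\ell}_i$ is zero. We may therefore write $\ell_i = e_ix_3$ with $e_i \in \CC$, and $\sum_i e_i \,\partial f_L/\partial x_i$ is divisible by $x_3^4$. It follows that \eqref{eqn:syzygy} also holds with $e_ix_0$ in place of $\bar{\ell}_i$, whence every $e_i$ is zero. This proves $(3)$. \qed

\subsection{Proof of Corollary \ref{cor:Fano}}
By \cite[Ch.~10, Ch.~12]{IP99}, only four families need to be considered. These are the quartic threefolds, the double Veronese cones $Y$, the blow-ups of such $Y$ in a smooth intersection of two members of $|-\frac{1}{2}K_Y|$, and the sextic double solids. The first contains a unirational member by \cite{Seg60}. The second does by \cite[Thm.~B]{Mas26}, hence so does the third. The fourth is handled by Theorem \ref{thm:main}. \qed

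\subsection{Proof of Theorem \ref{thm:higher}}
Let $Z$ be the double cover in the statement, and let $k' = k(s_4,\dots,s_n)$ be a rational function field. As $H \in (x_3,\dots,x_n)^5$, we have
$$H(x_0,x_1,x_2,x_3,s_4x_3,\dots,s_nx_3) = x_3^5L$$
for a linear form $L \in k'[x_0,x_1,x_2,x_3]$. Comparing the charts $x_3=1$ shows that $k(Z) \cong k'(X_L)$. By Theorem \ref{thm:main} over $k'$, this field embeds into a purely transcendental extension of $k'$, hence of $k$.

For the last assertion, note that $k$ has at least $7$ elements, so we may choose $\lambda \in k \setminus \{0, 5^{105}/6^{126}\}$. Take
$$H = \lambda x_3^6 + x_4^6 + \dots + x_n^6.$$
A common zero of the partial derivatives of the resulting sextic has $x_4 = \dots = x_n = 0$, and so gives a singular point of $X_{\lambda x_3}$. There is no such point by Theorem \ref{thm:main}, hence $Z$ is smooth. \qed

\begin{thebibliography}{CLOP26}

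\bibitem[CLOP26]{CLOP26}
I.~Cheltsov, K.~Loginov, D.~Orlov and Yu.~Prokhorov,
\emph{Unirational del Pezzo surfaces of degree one}.
arXiv:2608.15435.

\bibitem[CT26]{CT26}
I.~Cheltsov and Yu.~Tschinkel,
\emph{Potential density of rational points on sextic double solids}.
arXiv:2610.07479.

\bibitem[CMM02]{CMM02}
A.~Conte, M.~Marchisio and J.~P.~Murre,
\emph{On unirationality of double covers of fixed degree and large dimension; a method of Ciliberto}.
Algebraic geometry, 127--140, de Gruyter, Berlin, 2002.

\bibitem[Isk80]{Isk80}
V.~A.~Iskovskikh,
\emph{Birational automorphisms of three-dimensional algebraic varieties}.
J. Soviet Math. \textbf{13} (1980), 815--868.

\bibitem[IP99]{IP99}
V.~A.~Iskovskikh and Yu.~G.~Prokhorov,
\emph{Fano varieties}.
Algebraic geometry V, Encyclopaedia Math. Sci. \textbf{47}, Springer, Berlin, 1999.

\bibitem[Man86]{Man86}
Yu.~I.~Manin,
\emph{Cubic forms: algebra, geometry, arithmetic}.
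Second edition, North-Holland, Amsterdam, 1986.

\bibitem[Mas26]{Mas26}
A.~Massarenti,
\emph{Unirational Fano threefolds}.
arXiv:2608.22333.

\bibitem[Pie12]{Pie12}
M.~Pieropan,
\emph{On the unirationality of del Pezzo surfaces over an arbitrary field}.
Master's thesis, ALGANT, 2012.

\bibitem[Rei72]{Rei72}
M.~Reid,
\emph{The complete intersection of two or more quadrics}.
Ph.D. thesis, University of Cambridge, 1972.

\bibitem[SvL14]{SvL14}
C.~Salgado and R.~van Luijk,
\emph{Density of rational points on del Pezzo surfaces of degree one}.
Adv. Math. \textbf{261} (2014), 154--199.

\bibitem[Seg60]{Seg60}
B.~Segre,
\emph{Variazione continua ed omotopia in geometria algebrica}.
Ann. Mat. Pura Appl. (4) \textbf{50} (1960), 1--186.

\bibitem[Shi86]{Shi86}
T.~Shioda,
\emph{An explicit algorithm for computing the Picard number of certain algebraic surfaces}.
Amer. J. Math. \textbf{108} (1986), 415--432.

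\bibitem[Ula08]{Ula08}
M.~Ulas,
\emph{Rational points on certain del Pezzo surfaces of degree one}.
Glasg. Math. J. \textbf{50} (2008), 557--564.

\end{thebibliography}

\end{document}
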